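# Sarnak's conjecture for sequences of polynomial complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Möbius function is orthogonal, with ordinary Cesàro averages, to every sequence of polynomial word complexity and to every topological dynamical system of finite polynomial entropy. Nothing is assumed about invariant measures. In particular, Sarnak's conjecture holds for all morphic sequences, which solves a problem of Drmota, Müllner and Spiegelhofer. It also holds for all interval exchange transformations and all Hölder skew products on tori.

## 1. Introduction

Write $\mathbb E_{n\le X}$ for the average over the integers $1\le n\le X$, and $[H]=\{1,\dots,H\}$. A function is *1-bounded* if its modulus is at most 1. Sarnak's conjecture [Sa] asserts that
$$\mathbb E_{n\le N}\,\mu(n)a(n)\longrightarrow0\qquad(N\to\infty)\tag{1}$$
for every sequence $a$ of zero entropy. For finite-valued $a$, zero entropy means that the number $\kappa_a(H)$ of distinct words $(a(n+1),\dots,a(n+H))$ is $e^{o(H)}$. We prove (1) whenever $\kappa_a(H)$ grows polynomially. It is enough to count words approximately.

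For bounded $a:\mathbb N\to\mathbb C$, let $S_a(H,\delta)$ be the least size of a set $\mathcal W\subset\mathbb C^H$ such that
$$\min_{w\in\mathcal W}\ \mathbb E_{l\le H}|a(n+l)-w(l)|\le\delta\qquad\text{for all }n\ge0 .$$
We say that $a$ has *polynomial complexity* if there is a function $C(\cdot)$ such that
$$S_a(H,\delta)\le H^{C(\delta)}\qquad\text{for all }\delta>0,\ H\ge2.\tag{2}$$
Such sequences are closed under sums and products. Let $\mathcal A(C)$ be the set of 1-bounded sequences satisfying (2).

**Theorem 1.** *Every sequence of polynomial complexity satisfies (1). The same holds with the Liouville function $\lambda$ in place of $\mu$.*

Call a 1-bounded multiplicative function $f$ *non-pretentious* if, for every Dirichlet character $\chi$,
$$\inf_{|t|\le X}\ \sum_{p\le X}\frac{1-\operatorname{Re}\big(f(p)\overline{\chi(p)}p^{-it}\big)}p\longrightarrow\infty\qquad(X\to\infty).$$
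Both $\mu$ and $\lambda$ are non-pretentious [MRT, (1.12)], so Theorem 1 follows from the next result.

**Theorem 2.** *For every non-pretentious $f$ and every function $C$,*
$$\lim_{N\to\infty}\ \sup_{a\in\mathcal A(C)}\big|\mathbb E_{n\le N}f(n)a(n)\big|=0 .$$

**Corollary 3.** *Sarnak's conjecture holds for the following.*

1. *Every continuous map $T$ of a compact metric space $Z$ such that, for each $\delta>0$, the number of $\delta$-balls of $\max_{0\le l\le H}d(T^lx,T^ly)$ needed to cover $Z$ grows at most polynomially in $H$. This includes all systems of finite polynomial entropy. Here $\mathbb E_{n\le N}\mu(n)\phi(T^nx)\to0$ uniformly in $x$, for each continuous $\phi$.*
2. *Every morphic sequence.*
3. *Every orbit of every interval exchange transformation.*
4. *Every skew product $(x_1,\dots,x_m)\mapsto(x_1+\alpha,\ x_2+h_1(x_1),\ \dots,\ x_m+h_{m-1}(x_1,\dots,x_{m-1}))$ of $\mathbb T^m$ with Hölder continuous $h_i$.*
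5. *The time-one map of every Hölder time change of a unipotent flow on a compact homogeneous space.*

### Previous results

Under a complexity hypothesis alone, the best results known to me are these.

* With ordinary averages, Huang, Wang and Ye [HWY] treated systems of sub-polynomial measure complexity. This does not reach linear word complexity.
* With logarithmic averages, Frantzikinakis and Host [FH] treated linear word complexity, and McNamara [Mc] treated $\kappa_a(H)=o(H^2)$.
* Matomäki, Radziwiłł, Tao, Teräväinen and Ziegler [MRTTZ, Theorem 1.9] proved that $\lambda$ itself has superpolynomial word complexity.

The results of [HWY, FH, Mc] need hypotheses only on invariant measures or on words of positive density, so Theorem 1 does not contain them in full. A recent preprint [OA] announces the two-point Chowla conjecture with ordinary averages. The second moment method deduces (1) from it when $S_a(H,\delta)=o(H)$ for every $\delta$. We do not use that preprint.

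Part 2 of Corollary 3 is Problem 7 of Drmota, Müllner and Spiegelhofer [DMS2]. Known cases include automatic sequences [Mü] and the Zeckendorf sum of digits [DMS1, DMS2]. Part 3 was known for classes of three-interval exchanges [Bo, CE] and for almost every interval exchange [KLR]. Part 4 with $m=2$ was known for $C^{1+\varepsilon}$ cocycles [dF], following [LS, HWY, KLR].

Weakening "all $H$" in (2) to "infinitely many $H$" would yield the full logarithmic Sarnak conjecture, by Huang, Xu and Ye [HXY, Theorem 1.1]. Our proof gives no rate of convergence, and it does not address sums over primes.

### The method

Let $F$ be a nearly best mean-square approximation to $f$ on $[1,N]$ among sequences with polynomially many words at certain lengths $N^{o(1)}$. Then $f-F$ is nearly orthogonal to $a$. We prove Chowla-type estimates of arbitrarily high order for $F$, although they are unknown for $f$. A moment computation then shows that $F$ is nearly orthogonal to $a$ too.

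The estimates for $F$ come from two facts.

* A sequence with few words has the same statistics on the multiples of a typical large prime as on all integers (Section 4).
* The best approximation inherits multiplicativity from $f$. If $G$ is the best approximation on $[1,PN]$, for a suitable $P$, then $G(pn)\approx f(p)F(n)$ for most primes $p\approx P$ (Section 6).

Together they turn a correlation of $F$ into a correlation of $G$ averaged over prime dilates, which the main theorem of [MRTTZ] controls. The second fact requires moving an approximation from a smaller scale to a larger one without losing control of its complexity. We do this by a decoding argument based on the large sieve (Section 5). This step is what gives ordinary rather than logarithmic averages.

Averaging a correlation over prime dilates is Tao's idea [T1]. Combining few patterns with short-interval uniformity is the idea behind [MRTTZ, Theorem 1.9]. Projections onto classes of deterministic sequences appear in [KKLR], and Walsh [Wa] lifts local Fourier phases to larger scales.

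## 2. The analytic input

Let $\|\cdot\|_{U^s[M]}$ be the normalized Gowers norm on $[M]$. We use three known results.

**(A)** [MRTTZ, Theorem 1.5, summed over dyadic ranges]. If $f$ is non-pretentious and $s\ge1$, $\theta>0$ are fixed, then
$$\sup_{X^\theta\le H\le X^{1/2}}\mathbb E_{n\le X}\|f(n+\cdot)\|_{U^s[H]}\longrightarrow0\qquad(X\to\infty).$$

**(B)** [GT1, Theorem 7.2], with [GT2, GTZ]; see [FHK] for this formulation. Let $\vartheta(n)=\log n$ for prime $n$ and $\vartheta(n)=0$ otherwise. Put $W=\prod_{p\le y}p$ and $\vartheta_{W,b}(m)=\frac{\varphi(W)}W\vartheta(Wm+b)$. For every $s$,
$$\lim_{y\to\infty}\limsup_{M\to\infty}\max_{b\le W,\ (b,W)=1}\|\vartheta_{W,b}-1\|_{U^s[M]}=0 .$$

**(C)** The generalized von Neumann inequality [T2, §1.3]. If $c_1,\dots,c_s$ are distinct nonzero integers and $g_1,\dots,g_s$ are 1-bounded, then
$$\Big|\mathbb E_{x,m\le M}\,u(x)v(m)\prod_{i\le s}g_i(x+c_im)\Big|\ll_{c_1,\dots,c_s}\min\big(\|u\|_{U^{s+1}[M]}\|v\|_\infty,\ \|u\|_\infty\|v\|_{U^{s+1}[M]}\big).$$

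They enter only through the following standard consequence.

**Proposition 4.** *Let $f$ be non-pretentious. Fix $\rho>1$, $\theta>0$ and distinct nonzero integers $c_1,\dots,c_s$. As $X\to\infty$,*
$$\mathbb E_{P<p\le\rho P}\ \mathbb E_{n\le X}\,f(n)\prod_{i\le s}g_i(n+c_ip)=o(1),\tag{3}$$
*uniformly for $X^\theta\le P\le X^{1/3}$ and 1-bounded $g_i:\mathbb Z\to\mathbb C$. Here $p$ runs over primes.*

*Proof.* For $R\in\{\lfloor P\rfloor,\lfloor\rho P\rfloor\}$ put
$$\Gamma(\omega)=\mathbb E_{r\le R}\,\mathbb E_{n\le X}\ \omega(r)f(n)\prod_ig_i(n+c_ir).$$
By the prime number theorem it suffices to show that $\Gamma(\vartheta)=o(1)$. Fix $y$ and $W$ as in (B), and let $\omega_W(r)=\frac W{\varphi(W)}1_{(r,W)=1}$.

Replace $n$ by $n+x$ and average over $x\le R$. By (C) and (A),
$$|\Gamma(\omega_W)|\ll_W\mathbb E_{n\le X}\|f(n+\cdot)\|_{U^{s+1}[R]}+o(1)=o(1).$$

In $\Gamma(\vartheta-\omega_W)$, write $r=Wm+b$ with $b\le W$ and $m\le M=\lfloor R/W\rfloor-1$. This omits $O(W)$ values of $r$, and only $b$ coprime to $W$ contribute. Replace $n$ by $n+Wx$ and average over $x\le M$. For fixed $n$ and $b$, the $i$-th factor is a 1-bounded function of $x+c_im$. So (C) gives
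$$|\Gamma(\vartheta-\omega_W)|\ll\max_b\|\vartheta_{W,b}-1\|_{U^{s+1}[M]}+o(1),$$
with a constant independent of $W$. Let $X\to\infty$ and then $y\to\infty$. ∎

## 3. Simple sequences and best approximations

Suppose Theorem 2 is false. Then there are $\eta\in(0,1)$, an infinite set of integers $N$, and sequences $a=a_N\in\mathcal A(C)$ with
$$|\mathbb E_{n\le N}f(n)a(n)|\ge\eta.\tag{4}$$
The classical bound $\mathbb E_{n\le N}|f(n)|\ll\exp\big(-\sum_{p\le N}(1-|f(p)|)/p\big)$ [Te, Chapter III.3] then shows that
$$\sum_p\frac{1-|f(p)|}p<\infty.\tag{5}$$
Write $f(p)=|f(p)|\xi_p$ with $|\xi_p|=1$. For $\mu$ and $\lambda$ we have $\xi_p=-1$.

### Parameters and conventions

Fix integers $k,L\ge2$ with
$$k\ge2C(\eta/10),\qquad kL^{-1/4}\le\eta/10.\tag{6}$$
Fix $\varepsilon\in(0,1/10)$, sufficiently small in terms of $\eta,k,L$, and put $\rho=1+\varepsilon$.

Choose an integer $D=D(N)$, with $D\to\infty$ and $D=N^{o(1)}$, such that (3) holds uniformly for
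$$N\le X\le N^2,\qquad D\le P\le N^{1/3},\qquad |c_i|\le L.\tag{7}$$
This is possible by letting $\theta$ tend to $0$ sufficiently slowly in Proposition 4.

In Sections 3–7, every object may depend on $N$ unless it is called *fixed*, and all statements are for large $N$. Constants in $O(\cdot)$ and $\ll$ are **absolute**. Terms $o(1)$ tend to zero as $N\to\infty$, at a rate that may depend on fixed quantities. They can therefore be absorbed in $O(\varepsilon)$.

* A positive number is *moderate* if it is at most $D^A$ for some fixed $A$.
* A *scale* is a real number $X$ such that $X/N$ and $N/X$ are moderate.
* A sequence $\sigma$ on $\mathbb Z$, with values in any set, is *simple* if for every fixed $A\in\mathbb N$ there is a fixed $B$ with $\kappa_\sigma(D^A)\le D^B$.
* A *function of $\sigma$* is a sequence $n\mapsto\Phi(\sigma(n))$, where the map $\Phi$ is arbitrary.

For a family of such objects, indexed for instance by primes, we require the exponents $A,B$ to be uniform over the family. All our $o(1)$ terms are then uniform as well.

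A tuple of a fixed number of simple sequences is simple, and so is any function of a simple sequence. If $\sigma$ is simple and $d$ is a moderate integer, then the following sequences are simple:
$$n\bmod d,\qquad(\sigma(n+y))_{|y|\le d},\qquad\sigma(dn),\qquad\sigma^{[d]}(n):=\begin{cases}\sigma(n/d)&d\mid n,\\ *&d\nmid n.\end{cases}$$
Here $*$ is a new symbol. Indeed, their numbers of words of length $H$ are at most $d$, $\kappa_\sigma(H+2d)$, $\kappa_\sigma(dH)$ and $d\,\kappa_\sigma(H)$ respectively.

Put $\langle g,h\rangle_X=\mathbb E_{n\le X}\,g(n)\overline{h(n)}$ and $\|g\|_X^2=\langle g,g\rangle_X$. We use two facts about averages of bounded sequences without comment. Shifting $n$ by a moderate amount changes the average by $o(1)$. Multiplying the scale by $1+O(\varepsilon)$ changes it by $O(\varepsilon)$.

**Lemma 5.** *There is a 1-bounded simple sequence $\tilde a$ with $\mathbb E_{n\le N}|a(n)-\tilde a(n)|\le\eta/10$.*

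*Proof.* Let $\delta_t=2^{-t}\eta/20$. By (2), there is a set $\mathcal W_t$ of at most $D^{tC(\delta_t/2)}$ words *occurring in $a$*, of length $D^t$, such that every word of $a$ of that length is within mean distance $\delta_t$ of $\mathcal W_t$. Choose a rule that assigns to each such word a nearest element of $\mathcal W_t$.

Let $t_0$ be maximal with $D^{t_0}\le N$, so that $t_0\to\infty$. Cut $a$ into consecutive blocks of length $D^{t_0}$, and replace each by its assigned element of $\mathcal W_{t_0}$. Cut the result into blocks of length $D^{t_0-1}$. These are again words of $a$, so we can replace them by their assigned elements of $\mathcal W_{t_0-1}$. Continue down to $t=1$. Call the result $\tilde a$, and put $\tilde a(n)=0$ for $n\le0$.

The mean error on each block of length $D^{t_0}$ is at most $\sum_t\delta_t\le\eta/20$. Blocks of total length at most $2N$ cover $[N]$, which gives the error bound. For $t\le t_0$, each aligned block of $\tilde a$ of length $D^t$ is zero or is determined by an element of $\mathcal W_t$. Hence $\kappa_{\tilde a}(D^t)\le D^t(|\mathcal W_t|+1)^2$, and $\tilde a$ is simple. ∎

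### Best approximations

Define the fixed number
$$\Delta=\inf_{g,X}\ \liminf_{N\to\infty}\|f-g\|_X^2\in[0,1],$$
where the infimum is over all complex-valued simple $g=g_N$ and all scales $X=X_N$. Then
$$\|f-g\|_X^2\ge\Delta-o(1)\tag{8}$$
for every simple $g$ and every scale $X$. This is uniform over families, as one sees by choosing the worst member for each $N$. It remains true for $g,X$ defined only on an infinite subset of our $N$: take $g=0$ and $X=N$ elsewhere.

Put
$$\mathcal E(g,X)=\big|\,\|f-g\|_X^2-\Delta\,\big|.$$
Projecting the values of $g$ onto the unit disc preserves simplicity and does not increase $|f-g|$. So, after passing once to an infinite subset of our $N$, we have a 1-bounded simple $g_*$ and a scale $X_*$ with
$$\mathcal E(g_*,X_*)\le\varepsilon.\tag{9}$$

**Lemma 6.** *For 1-bounded simple $g,h$ and a scale $X$,*
$$\|g-h\|_X^2\le2\mathcal E(g,X)+2\mathcal E(h,X)+o(1),\tag{10}$$
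$$|\langle f-g,h\rangle_X|^2\le\mathcal E(g,X)+o(1).\tag{11}$$

*Proof.* For (10), apply (8) to $(g+h)/2$ in the identity
$$\tfrac12\|g-h\|_X^2=\|f-g\|_X^2+\|f-h\|_X^2-2\big\|f-\tfrac{g+h}2\big\|_X^2 .$$
For (11), let $z=\langle f-g,h\rangle_X$. Then $\|f-g-zh\|_X^2\le\|f-g\|_X^2-|z|^2$, and (8) applies to $g+zh$. ∎

## 4. Dilation by primes

**Lemma 7 (sampling).** *Let $X$ be a scale and let $\sigma$ be simple. Let $\mathcal D$ be a set of at least $D^{1/2}$ pairwise coprime moderate integers. For $d\in\mathcal D$ let $u_d$ be a 1-bounded function of $\sigma$. Then*
$$\mathbb E_{d\in\mathcal D}\big|\mathbb E_{m\le X/d}\,u_d(dm)-\mathbb E_{n\le X}\,u_d(n)\big|=o(1).$$

*Proof.* After multiplying each $u_d$ by a constant of modulus one, we may drop the absolute values. Let $M=\max\mathcal D$ and $\tau(n)=(\sigma(n-y))_{0\le y<M}$. The sequence $\tau$ takes at most $D^B$ values, for a fixed integer $B$.

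For a value $z$ of $\tau$ and $0\le y<d$, let $U_d(z,y)$ be the common value of $u_d(n-y)$ over all $n$ with $\tau(n)=z$. For all $n\in\mathbb Z$ set
$$\Psi_d(z,n)=U_d(z,\,n\bmod d)-\mathbb E_{0\le y<d}\,U_d(z,y).$$
Then $\Psi_d(\tau(n),n)=u_d(d\lfloor n/d\rfloor)-\mathbb E_{0\le y<d}\,u_d(n-y)$. So the quantity to be estimated is
$$\mathbb E_{n\le X}\,\mathbb E_{d\in\mathcal D}\,\Psi_d(\tau(n),n)+o(1).$$

Fix $z$. As a function of $n$, $\Psi_d(z,n)$ has period $d$, has mean zero and is bounded by 2. Let $r=2B+2$ and expand $|\mathbb E_d\Psi_d(z,n)|^{2r}$. Each product has period at most $M^{2r}$. By the Chinese remainder theorem, its mean vanishes if some $d$ occurs exactly once. At most $r^{2r}|\mathcal D|^r$ tuples have no such $d$. Therefore
$$\mathbb E_{n\le X}\big|\mathbb E_d\Psi_d(z,n)\big|^{2r}\ll4^r\big(r^{2r}D^{-r/2}+M^{2r}/X\big).$$
Summing over $z$ gives
$$\mathbb E_{n\le X}\big|\mathbb E_d\Psi_d(\tau(n),n)\big|^{2r}\ll4^r\big(r^{2r}D^{-1}+D^BM^{2r}/X\big)=o(1),$$
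because $D=N^{o(1)}$. Hölder's inequality finishes the proof. ∎

An *index* is an integer $j$ such that $\rho^j$ is moderate and at least $D$. Let $\mathcal P_j$ be the set of primes in $(\rho^j,\rho^{j+1}]$. Since $\log\rho\asymp\varepsilon$, the prime number theorem gives
$$|\mathcal P_j|\asymp\rho^j/j,\qquad|\mathcal P_j|\ge D^{3/4}.$$
For a set $J$ of indices put $\ell(J)=\sum_{j\in J}1/j$. Let $\mathbb E^*_{j\in J}$ denote the average with weights proportional to $1/j$.

Define commuting operators
$$V_pg(m)=\overline{\xi_p}\,g(pm).$$
For moderate $p$ they preserve simplicity. Lemma 7, applied to $|g-h|^2/4$, shows that they are isometries on average: for 1-bounded simple $g,h$ and **every** index $j$,
$$\mathbb E_{p\in\mathcal P_j}\|V_pg-V_ph\|_{X/\rho^j}^2=\|g-h\|_X^2+O(\varepsilon).\tag{12}$$

The next lemma is a form of Elliott's dual Turán–Kubilius inequality in which the test function may depend on the prime.

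**Lemma 8.** *Let $X$ be a scale and $J$ a set of indices with $\ell(J)\ge\varepsilon^{-2}$. Let $(\sigma_j)_{j\in J}$ be a family of simple sequences. For $p\in\mathcal P_j$ let $g_p$ be a 1-bounded function of $\sigma_j$. Then*
$$\mathbb E^*_{j\in J}\,\mathbb E_{p\in\mathcal P_j}\big|\mathcal E(V_pg_p,X/\rho^j)-\mathcal E(g_p,X)\big|\ll\varepsilon .$$

*Proof.* Put $\beta_d(n)=d1_{d\mid n}-1$. For bounded $u$ and moderate $d$,
$$\mathbb E_{n\le X}\,\beta_d(n)u(n)=\mathbb E_{m\le X/d}\,u(dm)-\mathbb E_{n\le X}\,u(n)+o(1).$$
Let $v$ be an arbitrary 1-bounded sequence. For $p\in\mathcal P_j$ let $u_p$ be a 1-bounded function of $\sigma_j$. We claim that
$$\mathbb E^*_{j\in J}\,\mathbb E_{p\in\mathcal P_j}\big|\mathbb E_{n\le X}\,\beta_p(n)u_p(n)v(n)\big|\ll\varepsilon.\tag{13}$$

Again we may drop the absolute values. Put $R_j=\mathbb E_{p\in\mathcal P_j}\beta_pu_p$. By Cauchy–Schwarz it suffices to bound $\|\mathbb E^*_jR_j\|_X$. Expand $\langle R_j,R_{j'}\rangle_X$ as an average over $p\in\mathcal P_j$ and $q\in\mathcal P_{j'}$. Terms with $p=q$ occur only when $j=j'$, and they contribute $O(\rho^j/|\mathcal P_j|)=O(j)$.

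For $p\ne q$ we have $\beta_p\beta_q=\beta_{pq}-\beta_p-\beta_q$, and $u_p\overline{u_q}$ is a function of the simple sequence $(\sigma_j,\sigma_{j'})$. The terms with $\beta_p$ contribute $o(1)$, by Lemma 7 with $q$ held fixed. The same holds for $\beta_q$. For $\beta_{pq}$, apply Lemma 7 to the products of $\lceil D^{1/2}\rceil$ disjoint pairs $(p,q)$, and average over all such collections of pairs. By symmetry all pairs receive the same weight, so these terms also contribute $o(1)$.

Thus $\langle R_j,R_{j'}\rangle_X=O(j1_{j=j'})+o(1)$. It follows that $\|\mathbb E^*_jR_j\|_X^2\ll\ell(J)^{-1}+o(1)$, which proves (13).

Apply (13) with $(v,u_p)$ equal to $(|f|^2,1)$, $(f,\overline{g_p})$ and $(1,|g_p|^2)$. This gives
$$\mathbb E^*_j\,\mathbb E_p\Big|\mathbb E_{m\le X/p}|f(pm)-g_p(pm)|^2-\|f-g_p\|_X^2\Big|\ll\varepsilon .$$
Since $f(pm)=f(p)f(m)$ unless $p\mid m$, the average over $m$ equals
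$$\|f-V_pg_p\|_{X/\rho^j}^2+O(\varepsilon+1-|f(p)|).$$
Finally, (5) gives $\mathbb E^*_j\mathbb E_p(1-|f(p)|)\ll\sum_{p>D}(1-|f(p)|)/p=o(1)$. ∎

In particular, good approximations pass to smaller scales.

**Lemma 9 (descent).** *Let $t$ be an integer with $\rho^{|t|}$ moderate. There is a set $J$ with $\ell(J)\ge2\varepsilon^{-2}$ such that $J$ and $J+t$ consist of indices and*
$$\mathbb E^*_{j\in J}\,\mathbb E_{p\in\mathcal P_{j+t'}}\ \mathcal E(V_pg,X/\rho^{j+t'})\ll\mathcal E(g,X)+\varepsilon$$
*for $t'\in\{0,t\}$, every 1-bounded simple $g$ and every scale $X$.*

*Proof.* Let $d=\log D/\log\rho$. Choose a fixed $A$ with $Ad\ge2|t|+2d$ and $\log A\ge3\varepsilon^{-2}$. Take $J=\mathbb Z\cap(Ad,A^2d]$, so that $\ell(J)=\log A+o(1)$. For $j\in J$ we have $d\le j/2\le j+t\le2j$. Hence $\ell(J+t)\ge\varepsilon^{-2}$, and the weights on $J$ and $J+t$ are comparable. Apply Lemma 8 to each of these sets with $g_p=g$. ∎

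## 5. Lifting to a larger scale

Given a simple sequence $h$, we want sequences $g_p$ with $V_pg_p\approx h$ for $p\in\mathcal P_j$. For a single $p$ this is trivial. To use Lemma 8, however, all the $g_p$ must be functions of *one* simple sequence. We show that this can be arranged when the dilates $V_ph$ nearly agree. The reason is that a word of $h$ can be approximately decoded from its values on a bounded number of random progressions.

**Lemma 10 (lifting).** *Let $h$ be 1-bounded and simple, let $Y$ be a scale and let $j$ be an index. Put $P=\rho^j$ and*
$$\gamma=\mathbb E_{p,q\in\mathcal P_j}\|V_ph-V_qh\|_{Y/P}^2 .$$
*There are a simple sequence $\sigma$ and 1-bounded functions $g_p$ of $\sigma$ such that*
$$\mathbb E_{p\in\mathcal P_j}\|h-V_pg_p\|_Y^2\ll\gamma+\varepsilon .$$
*The exponents witnessing the simplicity of $\sigma$ depend only on $\varepsilon$ and on the exponents for $h$ and $P$.*

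*Proof.* Let $H$ be a power of 2 with $4P^2\le H<8P^2$. Let $\mathcal W$ be the set of words of $h$ of length $H$, so that $|\mathcal W|\le D^B$ for a fixed $B$. Put $K=\lceil(4B+2)/\varepsilon\rceil$, which is fixed.

*Step 1: $K$ random progressions distinguish the words.* For $v:[H]\to[0,4]$ put
$$A(v)=\mathbb E_{l\le H}\,v(l),\qquad A_{q,b}(v)=\frac qH\sum_{l\le H,\ l\equiv b\ (q)}v(l).$$
Parseval's identity and the large sieve [IK, Chapter 7] give
$$\sum_{q\in\mathcal P_j}\mathbb E_{b\bmod q}|A_{q,b}(v)-A(v)|^2=\sum_{q\in\mathcal P_j}\sum_{c=1}^{q-1}\Big|\mathbb E_{l\le H}\,v(l)e^{2\pi icl/q}\Big|^2\le\frac{H+4P^2}{H^2}\sum_lv(l)^2\le32 .$$
Choose $q\in\mathcal P_j$ uniformly, and then $b\bmod q$ uniformly. The probability that $|A_{q,b}(v)-A(v)|>\varepsilon$ is at most $32\varepsilon^{-2}/|\mathcal P_j|\le D^{-1/2}$.

Call a tuple $(q_s,b_s)_{s\le K}$ *faithful* if
$$A(|w-w'|^2)\le\mathbb E_{s\le K}\,A_{q_s,b_s}(|w-w'|^2)+5\varepsilon\qquad\text{for all }w,w'\in\mathcal W.\tag{14}$$
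Let $v=|w-w'|^2$. Since $A_{q,b}(v)\ge0$ and $A(v)\le4$, the inequality in (14) holds unless at least $\varepsilon K$ of the pairs satisfy $|A_{q_s,b_s}(v)-A(v)|>\varepsilon$. Hence $K$ independent random pairs fail to be faithful with probability at most
$$D^{2B}\,2^K\,D^{-\varepsilon K/2}=o(1).$$

Now choose $q_1,\dots,q_K\in\mathcal P_j$ and an integer $0\le t<t_1:=\lfloor Y/H\rfloor$ independently and uniformly. Put $b_s=-tH\bmod q_s$. With probability $1-o(1)$ the $q_s$ are distinct. In that case, by the Chinese remainder theorem, $(b_s)_s$ is uniform up to a total variation error $O((2P)^K/t_1)=o(1)$. So this tuple too is faithful with probability $1-o(1)$.

*Step 2: decoding.* For $t\in\mathbb Z$ let $I_t=tH+[H]$. Let $w_t\in\mathcal W$ be the word of $h$ on $I_t$. For $p\in\mathcal P_j$ and $w\in\mathcal W$ define
$$\mathcal L_{p,t}(w)=\mathbb E_{s\le K}\ \frac{q_s}H\sum_{m\in I_t,\ q_s\mid m}\big|w(m-tH)-\xi_{q_s}V_ph(m/q_s)\big|^2 .$$
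Order $\mathcal W$, and let $\hat w_{p,t}$ be the first minimizer of $\mathcal L_{p,t}$. If the tuple of Step 1 is faithful, then
$$A(|\hat w_{p,t}-w_t|^2)\le5\varepsilon+2\mathcal L_{p,t}(\hat w_{p,t})+2\mathcal L_{p,t}(w_t)\le5\varepsilon+4\mathcal L_{p,t}(w_t).$$
Otherwise the left side is at most 4.

For $q\mid m$ we have $h(m)=\xi_qV_qh(m/q)$. So the average of $\mathcal L_{p,t}(w_t)$ over $p$, over $0\le t<t_1$ and over the $q_s$ is
$$\mathbb E_{p,q}\ \frac q{t_1H}\sum_{m\le t_1H/q}|V_qh(m)-V_ph(m)|^2=\gamma+O(\varepsilon).$$
Let $\hat h_p$ be the sequence whose word on each $I_t$ is $\hat w_{p,t}$. By the last two displays, we can choose $q_1,\dots,q_K$ so that
$$\mathbb E_p\|h-\hat h_p\|_Y^2\ll\gamma+\varepsilon.\tag{15}$$

*Step 3: one sequence contains the data for every $p$.* Define
$$\sigma(n)=\Big(n\bmod H,\ \big(h^{[q_s]}(n+y)\big)_{s\le K,\ |y|\le2PH}\Big).$$
This sequence is simple, with the stated uniformity, because $K$ is fixed.

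Let $p\notin\{q_1,\dots,q_K\}$ and $m\in I_t$. Since $p$ is odd, $pm\bmod H$ determines the position of $m$ in $I_t$. For each $m'\in I_t$, the symbol $h^{[q_s]}(pm')$ is the entry of $\sigma(pm)$ at $y=p(m'-m)$. This symbol tells us whether $q_s\mid m'$, and if so it gives $h(pm'/q_s)$.

Thus $p$ and $\sigma(pm)$ determine the function $\mathcal L_{p,t}$ on $\mathcal W$, and hence they determine $\hat h_p(m)$. In other words, $\hat h_p(m)=\Phi_p(\sigma(pm))$ for a 1-bounded map $\Phi_p$, which we extend by zero to any remaining values of $\sigma$. Put $g_p=\xi_p\,\Phi_p\circ\sigma$, so that $V_pg_p=\hat h_p$. For the at most $K$ excluded primes put $g_p=0$; they contribute $o(1)$. The lemma now follows from (15). ∎

## 6. Best approximations are multiplicative

So far we have a good approximation only at the scale $X_*$, over which we have no control. We first transport it to every scale.

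**Proposition 11.** *For every scale $X$ there is a 1-bounded simple $G$ with $\mathcal E(G,X)\ll\varepsilon^{1/2}$.*

*Proof.* Let $t$ be the integer with $\rho^t\le X_*/X<\rho^{t+1}$. Apply Lemma 9 to $(g_*,X_*)$ and use (9) and Markov's inequality. We get a set $J'$ of indices with $\ell(J')\ge\varepsilon^{-2}$ such that, for $j\in J'$ and $P=\rho^j$,
$$\mathbb E_{p\in\mathcal P_j}\mathcal E(V_pg_*,X_*/P)\ll\varepsilon,\qquad\mathbb E_{r\in\mathcal P_{j+t}}\mathcal E(V_rg_*,X/P)\ll\varepsilon.\tag{16}$$

Take $j\in J'$. The first bound and (10) give
$$\mathbb E_{p,q\in\mathcal P_j}\|V_pg_*-V_qg_*\|_{X_*/P}^2\ll\varepsilon .$$
Apply (12) with the index $j+t$ to each pair $p,q$. Since the dilations commute,
$$\mathbb E_{r\in\mathcal P_{j+t}}\,\mathbb E_{p,q\in\mathcal P_j}\|V_pV_rg_*-V_qV_rg_*\|_{X/P^2}^2\ll\varepsilon .$$
Together with the second bound in (16), this yields a prime $r$ for which $h=V_rg_*$ satisfies
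$$\mathcal E(h,X/P)\ll\varepsilon,\qquad\mathbb E_{p,q\in\mathcal P_j}\|V_ph-V_qh\|_{X/P^2}^2\ll\varepsilon .$$

Lemma 10 with $Y=X/P$ gives a simple $\sigma_j$ and 1-bounded functions $g_p$ of $\sigma_j$ with $\mathbb E_p\|h-V_pg_p\|_{X/P}^2\ll\varepsilon$. For 1-bounded $g,g'$ we have $|\mathcal E(g,Y)-\mathcal E(g',Y)|\le4\|g-g'\|_Y$. Therefore
$$\mathbb E_{p\in\mathcal P_j}\,\mathcal E(V_pg_p,X/\rho^j)\ll\varepsilon^{1/2}.$$

The numbers $P$ and $r$ are uniformly moderate for $j\in J'$, so the $\sigma_j$ are uniformly simple. Lemma 8 now gives $\mathbb E^*_{j\in J'}\mathbb E_{p\in\mathcal P_j}\mathcal E(g_p,X)\ll\varepsilon^{1/2}$. Take $G$ to be a best one of the $g_p$. ∎

**Proposition 12.** *There are an index $j$ and 1-bounded simple sequences $F,G$ such that, with $P=\rho^j$,*
$$\mathcal E(F,N)\ll\varepsilon^{1/2},\qquad\mathcal E(G,PN)\ll\varepsilon^{1/2},\qquad\mathbb E_{p\in\mathcal P_j}\|V_pG-F\|_N^2\ll\varepsilon^{1/2}.$$

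*Proof.* Take $F$ from Proposition 11 at the scale $N$. By Lemma 9 there is an index $j$ with
$$\mathbb E_{p\in\mathcal P_j}\,\mathcal E(V_pF,N/P)\ll\varepsilon^{1/2}.$$
Take $G$ from Proposition 11 at the scale $PN$. We compare $V_pG$ with $F$ after dilating both by a further prime.

Apply Lemma 9 with $t=j$. Use $t'=0$ for $(F,N)$ and for each $(V_pF,N/P)$. Use $t'=j$ for $(G,PN)$ and for $(F,N)$. Adding the four resulting bounds, we find an index $i$ with the following property. With $Y=N/\rho^i$, and averaging over $p\in\mathcal P_j$, $r\in\mathcal P_i$ and $q\in\mathcal P_{i+j}$, each of
$$\mathbb E_q\,\mathcal E(V_qG,Y),\qquad\mathbb E_r\,\mathcal E(V_rF,Y),\qquad\mathbb E_{p,r}\,\mathcal E(V_rV_pF,Y/P),\qquad\mathbb E_q\,\mathcal E(V_qF,Y/P)$$
is $O(\varepsilon^{1/2})$.

By (10), the first two bounds give $\mathbb E_{q,r}\|V_qG-V_rF\|_Y^2\ll\varepsilon^{1/2}$. Then (12) with the index $j$ gives
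$$\mathbb E_{p,q,r}\|V_pV_qG-V_pV_rF\|_{Y/P}^2\ll\varepsilon^{1/2}.$$
By (10) again, the last two bounds give
$$\mathbb E_{p,q,r}\|V_pV_rF-V_qF\|_{Y/P}^2\ll\varepsilon^{1/2}.$$
Hence $\mathbb E_{p,q}\|V_q(V_pG)-V_qF\|_{Y/P}^2\ll\varepsilon^{1/2}$. Since $Y/P=N/\rho^{i+j}$, we can remove $V_q$ by applying (12) with the index $i+j$ for each $p$. ∎

## 7. Proof of Theorem 2

Let $F,G,j,P$ be as in Proposition 12.

**Proposition 13.** *Let $l_1,\dots,l_{2k}\in[L]$, and suppose that some value occurs exactly once among them. Then*
$$\mathbb E_{n\le N}\prod_{i\le k}F(n+l_i)\overline{F(n+l_{k+i})}\ll k\,\varepsilon^{1/4}.$$

*Proof.* After conjugating and reordering, we may assume that $l_1$ occurs exactly once. For $p\in\mathcal P_j$ put
$$u_p(n)=\prod_{i\le k}G(n+pl_i)\overline{G(n+pl_{k+i})}.$$
In the correlation, replace each $F$ by $V_pG$ and average over $p$. The factors $\xi_p$ cancel. By Proposition 12 and Cauchy–Schwarz, the correlation equals
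$$\mathbb E_p\,\mathbb E_{m\le N}\,u_p(pm)+O(k\varepsilon^{1/4}).$$
All the $u_p$ are functions of the simple sequence $(G(n+y))_{|y|\le\lceil2PL\rceil}$. By Lemma 7,
$$\mathbb E_p\,\mathbb E_{m\le N}\,u_p(pm)=\mathbb E_p\,\mathbb E_{n\le PN}\,u_p(n)+O(\varepsilon).$$
Shift $n$ by $-pl_1$. The main term becomes $\mathbb E_{n\le PN}\,G(n)U(n)+o(1)$, where
$$U(n)=\mathbb E_{p\in\mathcal P_j}\prod_cG_c(n+cp).$$
Here $c$ runs over the distinct values of $l_i-l_1$ with $i\ge2$, all of which are nonzero. Each $G_c$ is a product of copies of $G$ and $\overline G$.

The sequence $U$ is 1-bounded. It is also simple, being a function of the same window of $G$. So (11) allows us to replace $G$ by $f$:
$$\mathbb E_{n\le PN}\,G(n)U(n)=\mathbb E_{n\le PN}\,f(n)U(n)+O(\varepsilon^{1/4}).$$
The last average is $o(1)$, by (3) in the range (7). ∎

We can now contradict (4). By (2) and (6), there is a set $\mathcal W\subset\mathbb C^L$ with $|\mathcal W|\le L^{k/2}$ that approximates every word of $a$ of length $L$ within mean distance $\eta/10$. Projecting onto the unit disc, we may take its elements to be 1-bounded. Put
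$$Z_w(n)=\mathbb E_{l\le L}\,F(n+l)w(l).$$
Averaging over shifts by $l\le L$ gives
$$|\mathbb E_{n\le N}F(n)a(n)|\le\frac\eta{10}+\mathbb E_{n\le N}\max_{w\in\mathcal W}|Z_w(n)|+o(1).$$

Expand $|Z_w|^{2k}$. At most $k^{2k}L^k$ tuples in $[L]^{2k}$ have no value occurring exactly once, and Proposition 13 applies to all the others. Thus
$$\mathbb E_{n\le N}|Z_w(n)|^{2k}\le k^{2k}L^{-k}+O(k\varepsilon^{1/4}).$$
Sum over $w$ and use Hölder's inequality:
$$\mathbb E_{n\le N}\max_w|Z_w(n)|\le\Big(k^{2k}L^{-k/2}+O\big(kL^{k/2}\varepsilon^{1/4}\big)\Big)^{1/(2k)}\le\frac{2\eta}{10}.$$
The last step uses (6) and the smallness of $\varepsilon$. It is legitimate because the implied constant is absolute.

On the other hand, Lemma 5 and (11) give
$$|\mathbb E_{n\le N}(f-F)(n)\,a(n)|\le\frac{2\eta}{10}+|\mathbb E_{n\le N}(f-F)(n)\,\tilde a(n)|\le\frac{2\eta}{10}+O(\varepsilon^{1/4}).$$
Altogether $|\mathbb E_{n\le N}f(n)a(n)|\le\eta/2+O(\varepsilon^{1/4})<\eta$. This contradicts (4) and proves Theorems 2 and 1. ∎

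## 8. Proof of Corollary 3

Implied constants in this section may depend on the system.

**Part 1.** By uniform approximation and scaling, we may assume that $\phi$ is 1-bounded and 1-Lipschitz. The covering hypothesis then places all the sequences $(\phi(T^nx))_n$, $x\in Z$, in a single class $\mathcal A(C)$. Apply Theorem 2.

**Part 2.** A morphic sequence has $\kappa_a(H)=O(H^2)$ [ELR; AS, §10.4].

**Part 3.** Let $T$ be an interval exchange and $\phi$ a step function. The map $x\mapsto(\phi(Tx),\dots,\phi(T^Hx))$ is a step function with $O(H)$ pieces. So $(\phi(T^nx))_n$ has $O(H)$ words of length $H$, for every $x$. Continuous functions on the closed interval are uniform limits of step functions.

**Parts 4 and 5.** It suffices to prove a bound
$$d(T^nx,T^ny)\ll n^A\,d(x,y)^\beta\qquad(n\ge1)\tag{17}$$
for some $A,\beta>0$. Indeed, a compact manifold has nets of polynomial size with mesh a small multiple of $(\delta H^{-A})^{1/\beta}$, so part 1 then applies.

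In part 4, let $\beta_0\le1$ be a common Hölder exponent of the $h_i$. By induction on $i$, the $i$-th coordinates of $T^nx$ and $T^ny$ differ by $O\big(n^{i-1}d(x,y)^{\beta_0^{i-1}}\big)$. This gives (17).

In part 5, the unipotent flow satisfies $d(u_sx,u_sy)\ll(1+|s|)^{A_0}d(x,y)$ for some $A_0$, because $\operatorname{Ad}(u_s)$ is polynomial in $s$. The time change is $T^nx=u_{s(x,n)}x$, where $\int_0^{s(x,n)}\tau(u_sx)\,ds=n$ and $\tau>0$ is $\beta$-Hölder. Hence $s(x,n)\ll n$ and $|s(x,n)-s(y,n)|\ll n^{A_0+1}d(x,y)^\beta$. This gives (17). ∎
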